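# A decomposition theorem for klt singularities and Namikawa's splitting problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universal quasi-étale cover of any klt singularity is, uniquely, a product of singularities with indecomposable tangent module. Up to isomorphism, every splitting of the tangent module comes from this product. For conical symplectic varieties the decomposition is equivariant and symplectic, which extends Nagaoka's decomposition beyond hypertoric varieties. We show that Namikawa's splitting problem has a negative answer for a prescribed $\mathbb C^*$-action, and a positive answer after changing the action on the cover.

## 1. Introduction

### Previous results

A conical symplectic variety $(Y,\omega)$ of weight $\ell$ is *irreducible* if every symplectic form of weight $\ell$ on it is a multiple of $\omega$. Namikawa [Nam, Problem 7.3] asked whether the universal cover of $Y$ is equivariantly a product of irreducible ones. Nagaoka [Nag] proved this for unimodular affine hypertoric varieties with their standard action.

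The strongest related results known to me are the following.

- Braun [Br] proved that regional fundamental groups of klt singularities are finite, so the universal cover always exists.
- Following Namikawa–Odaka [NO], Xu–Zhuang [XZ2] proved that every symplectic singularity is conical. Odaka [Od] proved that it is a hyperkähler cone. His proof splits a finite cover of a K-polystable cone along *parallel* foliations, and then deforms that cover in the Poisson setting.
- Höring [Hö] proved that a splitting of the tangent sheaf of a $\mathbb Q$-factorial klt Fano variety gives a product structure on a quasi-étale cover.
- For general klt germs, special splittings into summands of rank one were understood. A free tangent module forces smoothness [GKKP]. Summands that are all isomorphic [GKP, Proposition 4.1], or all $\mathbb Q$-Cartier [Pa, Lemma 2.18], force a quotient singularity.

### New results

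Our main theorem assumes no symplectic form, torus action or metric.

A *singularity* is the analytic germ of a normal complex algebraic variety, and klt means klt with zero boundary. Call a singularity *simply connected* if its regional fundamental group is trivial. This group is $\pi_1$ of the regular locus of a small conic neighbourhood. Call a singularity *prime* if it has positive dimension and its tangent module is indecomposable.

**Theorem A.** *Let $(X,x)$ be a simply connected klt singularity, for example the universal cover of an arbitrary klt singularity.*

1. *$X$ is a product of prime klt singularities. The factors are unique up to order and isomorphism.*
2. *For every decomposition $T_{X,x}=F_1\oplus F_2$, the factors can be grouped as $X\cong X'\times X''$ so that $F_1\cong p'^*T_{X'}$ and $F_2\cong p''^*T_{X''}$, where $p',p''$ are the projections.*
3. *If $F_1$ and $F_2$ are involutive, the product structure can be chosen so that these isomorphisms are equalities.*

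**Corollary B.** *A klt singularity is a quotient singularity in each of the following cases:*

- *it is isolated and its tangent module is decomposable;*
- *its tangent module is a direct sum of modules of rank at most two.*

*It is an abelian quotient singularity if and only if its tangent module is a direct sum of modules of rank one.*

One cannot weaken klt to log canonical: the tangent module of a Hilbert modular surface cusp splits.

**Theorem C.** *Let $(Y,\omega)$ be the universal cover of any conical symplectic variety, with the lifted action, and let $\ell$ be the weight of $\omega$.*

1. *There is an equivariant symplectic isomorphism $(Y,\omega)\cong\prod_i(Y_i,\omega_i)$, where each $Y_i$ is $\mathbb C^2$ or is prime at its vertex. The factors are unique up to order and equivariant symplectic isomorphism.*
2. *For every 2-form $\sigma$ of weight $\ell$ on $(Y_i)_{\rm reg}$, the endomorphism $\omega_i^{-1}\sigma$ is a scalar plus a nilpotent.*
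3. *Each $(Y_i,\omega_i)$ is irreducible for some conical action commuting with the given one. No change is needed if $Y$ is a K-polystable cone for the given action.*
4. *The change of action cannot be avoided in general. Namikawa's problem has a negative answer for a four-dimensional hypertoric variety with a nonstandard conical action.*

Theorem A uses a slope estimate from [XZ2]. Theorem C(3) uses [Od] and is close in spirit to it. The other parts of Theorem C use neither preprint.

The strategy of degenerating to a cone and deforming back comes from [NO, XZ2, Od]. The new steps are a splitting theorem for cones that needs no Ricci-flat metric (§3), and a deformation theorem for products that needs neither a Poisson structure nor integrability (§4).

## 2. Conventions and quoted results

A *cone* is $X=\operatorname{Spec}R$, where $R$ is a finitely generated normal $\mathbb N$-graded domain with $R_0=\mathbb C$. Its Euler field is denoted $E$. The graded automorphisms form a linear algebraic group $\operatorname{Aut}^{\rm gr}X$, whose Lie algebra consists of the vector fields of degree zero. These fields lift to a functorial projective resolution.

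The factors of a klt product are klt, and they are simply connected if the product is. An endomorphism $P$ of the tangent sheaf acts on reflexive 1-forms by its transpose $P^*$.

**(F1) Covers** [Br]. Regional fundamental groups of klt singularities are finite. Hence a klt singularity has a finite quasi-étale Galois cover by a simply connected klt singularity. For a cone, this cover is a cone after rescaling the grading; see [Nag, §2].

**(F2) Forms** [KS, Corollary 1.8, Theorem 1.11]. On a space with rational singularities, reflexive forms extend to resolutions. They pull back functorially along all morphisms between such spaces, compatibly with Kähler differentials.

**(F3) Krull–Schmidt.** Let $M$ be a finite module over a henselian Noetherian local ring. Idempotents lift from $\operatorname{End}M/\mathfrak m\operatorname{End}M$. Thus primeness can be tested over the henselian, analytic or complete local ring. Indecomposable modules have local endomorphism rings, so the Krull–Schmidt theorem and the exchange property hold.

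**(F4) Approximation** [Po]. A regular homomorphism of Noetherian rings is a filtered colimit of smooth ones. Also, suppose a finite polynomial system has a formal power series solution in which some components involve only a fixed subset of the variables. Then it has a solution in algebraic power series with the same property.

**(F5) Stable degeneration** [LX, XZ1], [XZ2, §§2 and 5]. Let $(X,x)$ be klt of dimension $n\ge2$, with $X$ affine. It has a stable degeneration to a klt cone $X_0$, with a Reeb vector $\xi$ generating a torus $\mathbb T$. Normalize Reeb vectors to have log discrepancy $n$. There are rational Reeb vectors $\xi_j\to\xi$ and Kollár components $(D_j,\Delta_j)$ over $x$ such that:

- (a) $\operatorname{gr}_{D_j}\mathcal O(X)\cong\mathcal O(X_0)$, with grading proportional to $\xi_j$;
- (b) $\delta_j:=\min\{1,\delta(D_j,\Delta_j)\}$ tends to $1$, where $\delta$ is the stability threshold;
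- (c) the canonical extension $\mathcal E_j$ of the orbifold cotangent sheaf of $(D_j,\Delta_j)$ satisfies $\mu_{\max}(\mathcal E_j)\le\delta_j\,\mu(\mathcal E_j)$ for the anticanonical polarization.

Statement (c) is the estimate underlying [XZ2, Theorem 1.6]. By [LXZ, Theorem 1.8], adding a suitable boundary $\mathbb Q$-linearly equivalent to $-(1-\delta_j)(K_{D_j}+\Delta_j)$ makes the pair K-semistable. The canonical extension of the new pair contains $\mathcal E_j$ and has slope $\delta_j\mu(\mathcal E_j)$. It is semistable by Guenancia's appendix to [XZ2].

**(F6) Equivalence of forms** [Nam, Theorem 3.1]. Two symplectic forms of the same nonzero weight on a cone differ by a graded automorphism.

**(F7) Hyperkähler cones** [Od, Theorems 1.1 and 1.2, Corollary 1.3]. Every symplectic singularity is the vertex germ of a K-polystable cone $(C,\mathbb T,\xi)$ carrying a $\mathbb T$-homogeneous symplectic form of $\xi$-weight $2$. On a K-polystable klt cone, with $\xi$ normalized as above, reflexive $p$-forms of weight $p$ are parallel for the Ricci-flat Kähler cone metric.

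## 3. Splitting cones

**Lemma 3.1.** *Let $X$ be a cone with rational singularities, and let $P\in\operatorname{End}T_X$. If a vector field $\eta$ of degree zero vanishes at $y$, then so does $P\eta$.*

*Proof.* The smallest algebraic subgroup of $\operatorname{Aut}^{\rm gr}X$ whose Lie algebra contains $\eta$ is connected and commutative, and it fixes $y$. By Borel's theorem it fixes a point $\tilde y$ over $y$ in the resolution. For a function $f$, the form $P^*df$ is regular on the resolution by (F2). Hence $(P\eta)f=(P^*df)(\eta)$ vanishes at $\tilde y$. ∎

The next proof uses Bott's transgression argument [Bo].

**Lemma 3.2.** *Let $X=\operatorname{Spec}R$ be a cone with rational singularities, and let $P\in\operatorname{End}T_X$ be an idempotent of degree zero. If $PE$ acts nilpotently on each $R_d$, then $P=0$.*

*Proof.* We may assume $n=\dim X\ge1$. Put $Q=1-P$ and $\eta=QE$. Choose $N>0$ such that the vertex is the only common zero of $R_N$.

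On $R_N$, the field $\eta$ acts as $N$ plus a nilpotent operator. Choose a basis $f_j$ in which this operator has norm at most $\varepsilon N$, with $\varepsilon$ small. Then $\rho=\sum|f_j|^2$ is proper, and
$$|\eta\rho-N\rho|\le\varepsilon N\rho .\tag{1}$$
On the resolution, away from the fibre over the vertex, define
$$\theta=\frac{\sum\bar f_j\,df_j}{\eta\rho},\qquad \theta'=\frac{\sum\bar f_j\,Q^*df_j}{\eta\rho}.$$
These are smooth $(1,0)$-forms by (F2). Since $Q\eta=\eta$, both take the value $1$ on $\eta$.

The odd derivation $D=\bar\partial+\iota_\eta$ has square zero. Put $\psi=\theta(1+\bar\partial\theta)^{-1}$, and define $\psi'$ similarly. Then $D\psi=D\psi'=1$, so $D(\psi\psi')=\psi'-\psi$. The components of type $(n,n-1)$ show that
$$\theta\wedge(\bar\partial\theta)^{n-1}-\theta'\wedge(\bar\partial\theta')^{n-1}$$
is $d$-exact.

Suppose $P\ne0$. On the regular locus, $\theta'$ is a section of the holomorphic subbundle $\operatorname{im}Q^*$, which has rank less than $n$. So the second term vanishes. Stokes' theorem on the compact manifold $\{\rho=1\}$ gives
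$$\int_{\rho=1}(\eta\rho)^{-n}\,d^c\rho\wedge(dd^c\rho)^{n-1}=0 .$$
The form $d^c\rho\wedge(dd^c\rho)^{n-1}$ defines a nonzero nonnegative measure there. By (1), $(\eta\rho)^{-n}$ has positive real part. This is a contradiction. ∎

**Proposition 3.3.** *Let $X=\operatorname{Spec}R$ be a klt cone with simply connected regular locus. Let $P\ne0,1$ be an idempotent of degree zero in $\operatorname{End}T_X$. Assume that the semisimple part of $PE$ preserves $P$. Then $X=Y_1\times Y_2$ as cones, and $P$ is the projection onto the tangent sheaf of the first factor.*

*The assumption holds if $\operatorname{im}P$ and $\ker P$ are involutive.*

*Proof.* Put $Q=1-P$. Write the Jordan decomposition $PE=s_1+\nu$, and put $s_2=E-s_1$. Then $QE=s_2-\nu$, and both $s_i$ preserve $P$. Define graded subalgebras
$$A_1=\ker s_2,\qquad A_2=\ker s_1 .$$

*Step 1: $R$ is finite over $A_1\otimes A_2$.* Let $I$ be the ideal generated by the elements of positive degree in $A_1$ and $A_2$. Suppose $V(I)$ is larger than the vertex.

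The connected commutative algebraic group generated by $E$ and $PE$ has a fixed point in $\operatorname{Proj}(R/I)$. So there are a point $y\in V(I)$, different from the vertex, and $\lambda\in\mathbb C$ such that $PE-\lambda E$ vanishes at $y$. By Lemma 3.1, so does $(1-\lambda)PE$. Since $E(y)\ne0$, we get $\lambda\in\{0,1\}$.

The semisimple part $s_1-\lambda E$ also vanishes at $y$. Choose a homogeneous $s_1$-eigenvector $f$ of positive degree with $f(y)\neq0$. Its eigenvalue under $s_1-\lambda E$ must be zero. Thus $f\in A_1\cup A_2$, which contradicts $y\in V(I)$.

So $V(I)$ is the vertex, and finiteness follows from the graded Nakayama lemma. By integral dependence, the eigenvalues of $s_1$ and $s_2$ on $R$ are nonnegative rational numbers. A multiple of each $s_i$ therefore generates a $\mathbb G_m$-action with nonnegative weights. The quotients $Y_i=\operatorname{Spec}A_i$ are cones, and they have rational singularities by Boutot's theorem [Bou]. Let $q_i:X\to Y_i$ be the quotient maps.

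*Step 2: $P^*dA_2=0$ and $Q^*dA_1=0$.* The action generated by $s_1$ extends to a morphism $a:\mathbb A^1\times X\to X$. Its value at $0$ is $a_0=\iota\circ q_2$, where $\iota:Y_2\to X$ is a section of $q_2$.

Let $\alpha$ be an $s_1$-invariant reflexive 1-form. By (F2), $a^*\alpha$ is regular on $\mathbb A^1\times X_{\rm reg}$. It restricts to $\alpha$ on every slice over $\mathbb G_m$, hence also on the slice over $0$. Thus $\alpha=q_2^*\iota^*\alpha$. So $q_2^*$ identifies reflexive 1-forms on $Y_2$ with $s_1$-invariant reflexive 1-forms on $X$.

Since $s_1$ preserves $P$, we obtain an idempotent $\bar P\in\operatorname{End}T_{Y_2}$ of degree zero. Applied to the Euler field of $Y_2$, it gives the derivation
$$f\longmapsto (P^*df)(E)=\nu f\qquad(f\in A_2).$$
This derivation is nilpotent in each degree. Lemma 3.2 gives $\bar P=0$, so $P^*dA_2=0$. The other equality is symmetric.

*Step 3: the product.* By Step 2, $\dim Y_1\le\operatorname{rk}P$ and $\dim Y_2\le\operatorname{rk}Q$. By Step 1, both are equalities, and $q=(q_1,q_2)$ is finite and surjective. Generically, $\operatorname{im}P=\ker dq_2$ and $\operatorname{im}Q=\ker dq_1$, so both distributions are involutive.

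Near a smooth point, Frobenius' theorem gives product coordinates $(u,v)$ in which $q=(q_1(u),q_2(v))$. Hence no ramification divisor of $q$ dominates both $Y_1$ and $Y_2$. By purity, $q$ is étale over a product $Y_1^\circ\times Y_2^\circ$ of smooth dense open sets.

Let $\Pi\subset\pi_1(Y_1^\circ)\times\pi_1(Y_2^\circ)$ be the corresponding subgroup of finite index. Put $\Pi_i=\Pi\cap\pi_1(Y_i^\circ)$, and let $Z_i\to Y_i$ be the normal finite cover defined by $\Pi_i$. There is a finite map $g:Z_1\times Z_2\to X$, étale over $Y_1^\circ\times Y_2^\circ$.

A meridian of a boundary divisor lies in one of the factors $\pi_1(Y_i^\circ)$. So a power of it lies in $\Pi$ exactly when it lies in $\Pi_1\times\Pi_2$. The ramification indices of the two covers therefore agree, and $g$ is quasi-étale. Since $X_{\rm reg}$ is simply connected, $g$ is an isomorphism.

Finally, $A_i$ is the kernel of a derivation, so it is algebraically closed in $R$. Hence $Z_i=Y_i$.

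For the last assertion, suppose both distributions are involutive. Since $E$ preserves them, in local product coordinates it has the form $E_1(u)+E_2(v)$. Thus $PE=E_1$ preserves $P$. The stabilizer of $P$ is an algebraic group, so the semisimple part preserves $P$ too. ∎

**Corollary 3.4.** *A klt cone $X$ with simply connected regular locus is a graded product of cones that are prime at their vertices. The factors are unique up to order and graded isomorphism.*

*Proof.* Suppose $X$ has positive dimension and is not prime. Let $\mathbb T\subset\operatorname{Aut}^{\rm gr}X$ be a maximal torus; it contains the grading torus. Put $\mathcal A=\operatorname{End}T_X$, and let $S$ be the maximal semisimple quotient of $\mathcal A/\mathfrak m\mathcal A$. By (F3), $S\ne\mathbb C$.

A torus acting on a product of matrix algebras fixes a full set of primitive idempotents. So $S^{\mathbb T}$ contains a nontrivial idempotent. It lifts along the surjection of finite-dimensional algebras $\mathcal A^{\mathbb T}\to S^{\mathbb T}$ to an idempotent $P$.

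The field $PE$ commutes with $\mathbb T$. By maximality, its semisimple part lies in $\operatorname{Lie}\mathbb T$, and therefore preserves $P$. Proposition 3.3 and induction give existence.

For uniqueness, let $R=\bigotimes A_i=\bigotimes A'_j$ be two such decompositions. The Euler fields of the factors generate two tori. After conjugating one decomposition, these tori commute, so the second torus preserves each $A_i$.

Choose minimal generators of $A_i$ that are eigenvectors for the second torus. Their weights occur in $\mathfrak m/\mathfrak m^2$, so each generator lies in some $A'_j$. Hence $A_i=\bigotimes_j(A_i\cap A'_j)$. Primeness gives $A_i\subset A'_j$ for some $j$, and symmetry gives equality. ∎

## 4. Deforming products

In this section, $\mathcal X\to\mathbb A^1_t$ is flat, affine and of finite type, with normal irreducible central fibre $X_0$. We are given an endomorphism $\mathcal P$ of the relative tangent bundle on the relative smooth locus. Its restriction to $X_0$ is $P_0$. Put $\Lambda_k=\mathbb C[t]/t^{k+1}$ and $\mathcal X_k=\mathcal X\times_{\mathbb A^1}\operatorname{Spec}\Lambda_k$.

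We use the following elementary formula. Let $\tau$ be a relative tensor field on a deformation over $\Lambda_{k-1}$ of a smooth variety $U$, and let $\tau_0$ be its reduction modulo $t$. Fix a lifting of the deformation to $\Lambda_k$. Differences of local lifts of $\tau$ define a class $\operatorname{ob}(\tau)$ in $H^1$ of the corresponding tensor bundle on $U$. This class vanishes exactly when $\tau$ lifts.

Any other lifting of the deformation is obtained by regluing with $1+t^k\kappa_{\alpha\beta}$, for a class $\kappa\in H^1(U,T_U)$. Under this regluing,
$$\operatorname{ob}(\tau)\ \text{ changes by }\ \pm L_\kappa\tau_0 .\tag{2}$$

**Lemma 4.1.** *If $(V,o)$ is a simply connected singularity, every finite étale cover of the regular locus of $\operatorname{Spec}\widehat{\mathcal O}_{V,o}$ is trivial.*

*Proof.* By (F4), the cover is pulled back from a cover of $V'_{\rm reg}$, where $V'\to V$ is smooth and $\operatorname{Spec}\widehat{\mathcal O}_{V,o}\to V'$ is a $V$-morphism. At the image $o'$ of the closed point, $V'$ is analytically the product of $(V,o)$ and a smooth germ. So the normalization of $V'$ in the cover is étale over $o'$. Its pull-back to the complete local ring is finite étale, hence trivial. ∎

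**Proposition 4.2.** *Suppose $X_0=(Z_1\times Z_2)/G$, where the $Z_i$ are klt cones of positive dimension. Suppose the finite group $G$ acts diagonally by graded automorphisms, faithfully on each factor, and $P_0$ is induced by the projection onto $T_{Z_1}$. If $\mathcal X$ is normal and simply connected at the vertex $o\in X_0$, then $G=1$.*

*Proof.* We extend the cover formally and apply Lemma 4.1.

Put $Z=Z_1\times Z_2$ and $B=\mathcal O(Z)$. Choose nonzero invariants $h_i\in\mathcal O(Z_i)$ such that $G$ acts freely on $\{h_i\ne0\}$. Then $G$ acts freely on
$$W=Z\setminus\{h_1=h_2=0\}.$$
The étale map $W\to X_0$ lifts uniquely to étale maps $\mathcal W_k\to\mathcal X_k$. Put $\mathcal B_k=H^0(\mathcal W_k,\mathcal O)$, so that $\mathcal B_0=B$.

We claim that $\mathcal B_k\to\mathcal B_{k-1}$ is surjective. By induction, $\mathcal Z=\operatorname{Spec}\mathcal B_{k-1}$ is a flat deformation of $Z$ containing $\mathcal W_{k-1}$ as an open subscheme. The obstruction to lifting a function lies in
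$$H^1(W,\mathcal O)=\varinjlim_m B/(h_1^m,h_2^m).$$
Since $B$ is Cohen–Macaulay, an element of this module vanishes if it vanishes at the generic points of $\{h_1=h_2=0\}$.

We may therefore work on a smooth affine open set $V=V_1\times V_2$ containing such a point. We choose it with étale coordinates $u_i$ on $V_1$ and $v_j$ on $V_2$, so that $V\setminus W=\{u_1=v_1=0\}$.

The smooth affine scheme $\mathcal Z|_V$ has a lifting $\mathcal V$ over $\Lambda_k$. The pull-back of $\mathcal P$ extends across codimension two to $\mathcal Z|_V$, and then lifts to $\mathcal V$. It also lifts to $\mathcal W_k|_{V\cap W}$. By (2), the difference $\kappa$ of these two liftings over $V\cap W$ satisfies $L_\kappa P_0=0$.

Write $\kappa=\sum a_i\partial_{u_i}+\sum b_j\partial_{v_j}$, with coefficients in
$$H^1(V\cap W,\mathcal O)=\frac{\mathcal O(V_1)[u_1^{-1}]}{\mathcal O(V_1)}\otimes\frac{\mathcal O(V_2)[v_1^{-1}]}{\mathcal O(V_2)} .$$
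Evaluating $L_\kappa P_0$ on $\partial_{v_1}$ and $\partial_{u_1}$ gives $\partial_{v_1}a_i=0$ and $\partial_{u_1}b_j=0$. Both operators are injective on this module, because they raise the pole order. Hence $\kappa=0$. Functions on $\mathcal Z|_V$ lift to $\mathcal V$, so the claim follows.

It follows that $\varprojlim\mathcal B_k$ is finite over the $t$-adic completion of $\mathcal O(\mathcal X)$, has no $t$-torsion, and reduces to $\mathcal B_k$ modulo $t^{k+1}$. Let $S$ be its base change to $\widehat{\mathcal O}_{\mathcal X,o}$. Then $S/tS$ is the completion of $B$ at the vertex, so $S$ is a local domain.

By the local flatness criterion, $S$ is étale of degree $|G|$ over the points of $\{t=0\}$ lying in $W/G$. Thus the branch locus meets $\{t=0\}$ in dimension at most $\dim X_0-2$. It therefore has codimension at least two in $\operatorname{Spec}\widehat{\mathcal O}_{\mathcal X,o}$. Purity and Lemma 4.1 give $|G|=1$. ∎

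**Proposition 4.3.** *Suppose $X_0=Z_1\times Z_2$ and $P_0$ is the projection onto $T_{Z_1}$. Then near any $o\in X_0$, the family $\mathcal X$ is analytically isomorphic over $\mathbb A^1$ to $\mathcal Z_1\times_{\mathbb A^1}\mathcal Z_2$, where $\mathcal Z_i$ is an algebraic germ with central fibre $Z_i$.*

*Proof.* Put $U_i=(Z_i)_{\rm reg}$ and $U=U_1\times U_2$. By normality, an infinitesimal deformation of $X_0$ is recovered from its restriction to $U$ by taking global functions. The same holds for $Z_i$. In particular, the space $T^1(Z_i)$ of first-order deformations embeds in $H^1(U_i,T_{U_i})$.

*Step 1: each $\mathcal X_k$ is isomorphic, as a deformation of $X_0$, to a product of deformations of the $Z_i$.* We do not require these isomorphisms to be compatible as $k$ varies.

Suppose $\mathcal X_{k-1}=\mathcal Y_1\times_{\Lambda_{k-1}}\mathcal Y_2$. First, $\mathcal Y_1$ lifts to $\Lambda_k$. Indeed, a section of $\mathcal Y_2$ through a smooth point is cut out by a regular sequence over an affine open set $V_2\subset Z_2$. Lift this sequence to $\mathcal X_k|_{Z_1\times V_2}$. Its zero scheme is a flat lifting $\mathcal Y_1'$ of $\mathcal Y_1$. Similarly we obtain $\mathcal Y_2'$.

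The liftings $\mathcal X_k$ and $\mathcal X'=\mathcal Y_1'\times_{\Lambda_k}\mathcal Y_2'$ differ by a class
$$\kappa=\kappa_1+\kappa_2\in T^1(X_0)=\big(T^1(Z_1)\otimes\mathcal O(Z_2)\big)\oplus\big(\mathcal O(Z_1)\otimes T^1(Z_2)\big).$$
View $\kappa_1$ as a regular function on $Z_2$ with values in $T^1(Z_1)$.

Let $O_i\subset H^1(U_i,T_{U_i})$ be the linear space of classes $\operatorname{ob}(\zeta)$, where $\zeta$ runs over relative vector fields on $\mathcal Y_i|_{U_i}$ that vanish modulo $t$. By (2), these classes do not depend on $\mathcal Y_i'$.

Let $\beta$ be the block of $\mathcal P|_{\mathcal X_{k-1}}$ that maps the second tangent summand to the first. It vanishes modulo $t$. Since $\mathcal P$ lifts to $\mathcal X_k$, formula (2) shows that the obstruction to lifting $\beta$ to $\mathcal X'$ is, up to sign, the corresponding block of $L_\kappa P_0$.

That block is $d\kappa_1$. Indeed, for local vector fields $\zeta$ on $U_1$ and $\gamma$ on $U_2$, and a function $g$ on $U_2$,
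$$(L_{g\zeta}P_0)(\gamma)=\gamma(g)\,\zeta ,$$
while $\kappa_2$ contributes nothing to this block.

Take $z\in U_2$ and $\gamma\in T_zU_2$. Lift them to a section of $\mathcal Y_2'$ and a tangent vector along it. Evaluating $\beta$ there gives a vector field on $\mathcal Y_1|_{U_1}$ that vanishes modulo $t$ and has obstruction $\pm d\kappa_1(\gamma)$. Thus $d\kappa_1$ takes values in $O_1$, so $\kappa_1$ is constant modulo $O_1$.

Change $\mathcal Y_1'$ by one value of $\kappa_1$, and argue symmetrically for $\kappa_2$. We may then assume
$$\kappa_1\in O_1\otimes\mathcal O(Z_2),\qquad\kappa_2\in\mathcal O(Z_1)\otimes O_2 .$$
Lifting the coefficient functions, we find a vector field $\zeta$ on $\mathcal X_{k-1}|_U$ that vanishes modulo $t$ and has $\operatorname{ob}(\zeta)=\kappa$.

Choose local lifts $\zeta_\alpha$ to $\mathcal X'$, and write $\zeta_\alpha-\zeta_\beta=t^k\kappa_{\alpha\beta}$. Since these lifts vanish modulo $t$,
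$$\exp(\zeta_\alpha)\exp(-\zeta_\beta)=1+t^k\kappa_{\alpha\beta}.$$
So the cocycle that reglues $\mathcal X'|_U$ into $\mathcal X_k|_U$ is a coboundary of automorphisms that are the identity modulo $t$. Hence $\mathcal X_k\cong\mathcal X'$ as deformations of $X_0$.

*Step 2: convergence.* Write $Z_1=\{f(w)=0\}$, where $w$ is a tuple of coordinates and $f$ is a vector of polynomials. Lift $w$ to $\mathcal X$ and add further coordinates $u$, so that $\mathcal X=\{F(w,u,t)=0\}$ and $o$ is the origin.

Consider the system
$$f(w)+t\,h(w,t)=M(w,u,t)\,F\big(w+t\psi(w,u,t),\,u,\,t\big)\tag{3}$$
in the unknown vectors $h,\psi$ and the unknown matrix $M$. Step 1 gives a solution modulo $t^{k+1}$ for every $k$: replace $w$ by coordinates on the first factor of $\mathcal X_k$.

The Taylor coefficients of (3) are polynomial equations in countably many unknowns, and every finite subsystem is solvable. They lie in a maximal ideal. Its residue field has countable dimension over $\mathbb C$, so it equals $\mathbb C$. Thus (3) has a formal solution. By (F4) it has an algebraic solution, with $h$ still depending only on $(w,t)$.

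This gives a map of germs over $\mathbb A^1$,
$$p_1:(\mathcal X,o)\to\mathcal Z_1:=\{f+th=0\},$$
which is the first projection on $X_0$. Construct $p_2$ similarly.

The map $(p_1,p_2)$ to the fibre product is an isomorphism on central fibres. The induced map of analytic local rings is therefore surjective. Its kernel $K$ satisfies $K=tK$, because $\mathcal X$ is flat. So $K=0$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** *In (F5), for $j\gg0$ the grading $\xi_j$ has the following properties. The module $\operatorname{End}T_{X_0}$ lives in degrees $\ge0$, and $\operatorname{Hom}(\wedge^2T_{X_0},T_{X_0})$ lives in degrees $>0$.*

*Proof.* Graded reflexive modules on $X_0$ correspond to reflexive sheaves on the quotient stack of the punctured cone. Under this correspondence, $\Omega=\Omega^{[1]}_{X_0}$ is the canonical extension $\mathcal E_j$.

Normalize slopes so that a free module generated in $\xi_j$-weight $a$ has slope $-a$. The log discrepancy is $n$, so $\mu(\Omega)=-1$. By (F5)(c),
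$$\mu_{\max}(\Omega)\le-\delta_j,\qquad\mu_{\min}(\Omega)\ge-n+(n-1)\delta_j .$$
In characteristic zero, $\mu_{\max}(\Omega^{[p]})\le p\,\mu_{\max}(\Omega)$. A nonzero map $\Omega\to\Omega^{[p]}$ of $\mathbb T$-weight $m$ therefore satisfies
$$\langle m,\xi_j\rangle\ \ge\ \mu_{\min}(\Omega)-p\,\mu_{\max}(\Omega)\ \ge\ (n-1+p)\delta_j-n .$$
Letting $j\to\infty$ gives $\langle m,\xi\rangle\ge p-1$.

Since $\xi$ generates $\mathbb T$, we have $\langle m,\xi\rangle=0$ only for $m=0$. Apply the inequality for $p=1,2$ to finite sets of homogeneous generators of the two modules, and take $\xi_j$ close enough to $\xi$. ∎

### Existence

By induction on dimension, it suffices to show that $X$ is a nontrivial product if $T_{X,x}$ is decomposable. By (F3), after passing to an affine étale neighbourhood there is an algebraic idempotent $P\ne0,1$ in $\operatorname{End}T_X$.

Take $D=D_j$ as in Lemma 5.1, with valuation ideals $\mathfrak a_m$, and form the degeneration
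$$\mathcal X=\operatorname{Spec}\bigoplus_{m\in\mathbb Z}\mathfrak a_m t^{-m}\longrightarrow\mathbb A^1,\qquad\deg t=-1 .$$
It is normal, its central fibre is $X_0$, and $\mathcal X\setminus X_0=X\times\mathbb G_m$. Let $o$ be the vertex of $X_0$.

*The idempotent extends.* On $X\times\mathbb G_m$, $P$ defines an invariant relative endomorphism $\mathcal P$. If it had a pole of order $e>0$ along $X_0$, then $t^e\mathcal P$ would restrict to a nonzero endomorphism of $T_{X_0}$ of degree $-e$. Lemma 5.1 excludes this.

So $\mathcal P$ extends over the relative smooth locus. Its restriction $P_0$ is an idempotent of degree zero, of the same rank as $P$. Put $Q_0=1-P_0$. The tensors $Q_0[P_0\,\cdot,P_0\,\cdot]$ and $P_0[Q_0\,\cdot,Q_0\,\cdot]$ have degree zero, so they vanish by Lemma 5.1. Thus $\operatorname{im}P_0$ and $\ker P_0$ are involutive.

*The central fibre is a quotient of a product.* By Proposition 3.3, the universal cover of $X_0$ is a product $\tilde Z_1\times\tilde Z_2$ inducing $P_0$. The deck group $\Gamma$ preserves $P_0$ and the grading, so it acts diagonally.

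Let $N_1$ be the kernel of its action on $\tilde Z_2$, and $N_2$ the kernel of its action on $\tilde Z_1$. Put $Z_i=\tilde Z_i/N_i$ and $G=\Gamma/N_1N_2$. Then $X_0=(Z_1\times Z_2)/G$, and $G$ acts faithfully on each $Z_i$. The $Z_i$ are klt because $Z_1\times Z_2\to X_0$ is quasi-étale.

*The germ $(\mathcal X,o)$ is simply connected.* The algebra $\mathcal O(\mathcal X)$ is generated by $t$ and finitely many elements $z_a=f_at^{-d_a}$ with $d_a>0$. Put $r=\max_a|f_a|^{1/d_a}$ on $X$. Let $N_\varepsilon$ be the regular locus of the neighbourhood $\{|t|<\varepsilon,\ |z_a|<\varepsilon^{d_a}\}$ of $o$. Then
$$N_\varepsilon\setminus X_0=\{(p,t):p\in X_{\rm reg},\ r(p)/\varepsilon<|t|<\varepsilon\}\simeq\{p\in X_{\rm reg}:r(p)<\varepsilon^2\}\times S^1 .$$
By semialgebraic triviality, for small $\varepsilon$ the first factor computes the regional fundamental group of $(X,x)$. So it is simply connected.

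Hence $\pi_1(N_\varepsilon\setminus X_0)=\mathbb Z$, detected by the winding number of $t$. This group surjects onto $\pi_1(N_\varepsilon)$. A meridian of the reduced divisor $X_0$ generates it and is contractible in $N_\varepsilon$. So $\pi_1(N_\varepsilon)=1$.

*Conclusion.* Proposition 4.2 gives $G=1$. By Proposition 4.3, $\mathcal X$ is a fibre product near $o$. The points $(x,t)$ tend to $o$ as $t\to0$, since all $z_a$ vanish on them. Restricting to a nearby fibre shows that $(X,x)$ is a product of two algebraic germs. By semicontinuity their dimensions are at most $\dim Z_1$ and $\dim Z_2$, so both have positive dimension. ∎

### Uniqueness

Uniqueness of direct factors of algebraic germs is due to Hauser–Müller [HM2]. Here is a short proof in our setting.

Let $X=\prod_{i=1}^sX_i=\prod_jX'_j$ be prime decompositions, with projections $p_i$ and $p'_j$. The modules $p_i^*T_{X_i}$ are indecomposable, by restriction to $X_i$ and Nakayama's lemma. So are their duals. The exchange property gives an index $j$ with
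$$\Omega_X^{[1]}=p_j'^*\Omega^{[1]}_{X'_j}\oplus\bigoplus_{i>1}p_i^*\Omega^{[1]}_{X_i}.$$

Put $\Phi=(p'_j,p_2,\dots,p_s)$. By (F2), every reflexive 1-form on $X$ pulls back to zero on a disc contained in a fibre of $\Phi$. Such a disc is constant, so $\Phi$ is finite. The displayed equality shows that $\Phi$ is étale at smooth points with smooth image. Its target is simply connected, so $\Phi$ is an isomorphism. In particular $X_1\cong X'_j$.

Now replace $p_2,\dots,p_s$ in turn. The indices $j$ obtained are distinct because the sums are direct. By dimension, they exhaust the second decomposition. ∎

### Parts (2) and (3)

By the exchange property, some partial sum of the $p_i^*T_{X_i}$ is a complement to $F_2$. Let $X'$ be the product of those factors and $X''$ the product of the others. This proves (2).

For (3), write $F_2$ as the graph of $\beta:p''^*T_{X''}\to p'^*T_{X'}$. Let $\tilde X''\to X''$ be a resolution, and let $K$ be the reduced fibre over the base point. For a function $f$ on $X'$, the form $\beta(\cdot)f$ is a section of $p''^*\Omega^{[1]}_{X''}$. By (F2), $\beta$ extends to $X'\times\tilde X''$ and kills vectors tangent to $K_{\rm reg}$.

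Take coordinates $w_a$ near $e\in K$. The vector fields $\partial_{w_a}+\beta(\partial_{w_a})$ commute, since $F_2$ is involutive. Their flows give a unique germ
$$\phi_e:(X'\times\tilde X'',(x',e))\to X'$$
that is invariant under these fields and is the identity on $X'\times\{e\}$.

Because $\beta$ kills the directions along $K$, the map $\phi_e$ is also the identity on $X'\times\{e'\}$ for nearby $e'\in K$. So these germs glue along $\{x'\}\times K$. By normality they descend to a map $\phi:X\to X'$.

The map $\phi$ is the identity on $X'\times\{x''\}$. Hence $(\phi,p'')$ is a new product structure, and $F_2=\ker d\phi$. Now repeat the argument for $F_1$, which changes only the second projection. ∎

### Proof of Corollary B

A splitting pulls back to the universal cover. A product of two germs of positive dimension that is smooth outside one point is smooth. Simply connected klt singularities of dimension at most two are also smooth. So in both listed cases the cover is smooth by Theorem A, and $X\cong\mathbb C^n/\Gamma$.

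A splitting into modules of rank one gives a $\Gamma$-invariant splitting of $T_0\mathbb C^n$ into lines, so $\Gamma$ is abelian. The converse follows by diagonalizing $\Gamma$. ∎

## 6. Proof of Theorem C

**(1)** By Corollary 3.4, $Y=Y_0\times Y_1\times\dots\times Y_s$ as cones. Here $Y_0$ is an affine space collecting the one-dimensional factors, and the other factors are prime of dimension at least two.

The Künneth formula on the regular loci gives
$$\omega=\sum_{i=0}^s\omega_i+\omega'',$$
where $\omega_i$ is a closed form of weight $\ell$ on $Y_i$. The form $\omega''$ is a sum of terms of two kinds:

- multiples of 2-forms by functions in the maximal ideal $\mathfrak m$ of the vertex;
- multiples of $\alpha\wedge\beta$, where $\alpha$ and $\beta$ are reflexive 1-forms on different factors.

We claim that $\omega^{-1}\omega''$ lies in the Jacobson radical of $\operatorname{End}T_{Y,0}$. This is clear for terms of the first kind.

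For the second kind, we may assume that $\alpha$ comes from $Y_i$ with $i\ge1$. Then $\alpha(T_{Y,0})\subset\mathfrak m$, since otherwise $T_{Y_i,0}$ would have a free summand. Consequently $1-v\otimes\alpha$ is invertible for every vector field $v$. The operators $v\otimes\alpha$ form a left ideal, so they lie in the radical. Their $\omega$-adjoints lie in the radical as well. The endomorphism $\omega^{-1}(\alpha\wedge\beta)$ is a sum of operators of these two types, which proves the claim.

Thus $\sum\omega_i$ is nondegenerate on the regular locus near the vertex, and hence on all of it by homogeneity. By (F6), it is equivalent to $\omega$ under a graded automorphism. Each $(Y_i,\omega_i)$ is a conical symplectic variety by (F2).

By (F6) again, $\omega_0$ is equivalent to its constant-coefficient part. A homogeneous Darboux basis then splits $Y_0$ into planes with weights $(a,\ell-a)$. Uniqueness follows from Corollary 3.4 and (F6).

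**(2)** On a plane, every 2-form of weight $\ell$ is a multiple of the symplectic form. On a prime factor, $\omega_i^{-1}\sigma$ lies in the degree-zero part of $\operatorname{End}T_{Y_i}$. This finite-dimensional algebra has no nontrivial idempotents, so each of its elements is a scalar plus a nilpotent.

**(3)** Planes are already irreducible. Let $Y_i$ be prime. By (F7), its germ is the vertex of a K-polystable cone $(C,\mathbb T,\xi)$, with a homogeneous symplectic form $\sigma_0$ of $\xi$-weight $2$.

Every reductive group of automorphisms of an algebraic germ is conjugate into one fixed maximal reductive group [HM1]. So we may assume that $\mathbb T$ commutes with the given $\mathbb C^*$-action. Each action then preserves the finite-dimensional weight spaces of the other. The two actions have the same algebra of finite vectors, so $Y_i=C$.

Let $\sigma$ be a 2-form of $\xi$-weight $2$. By (F7), $\sigma_0^{-1}\sigma$ is parallel. Orthogonal projection onto one of its eigenbundles is a nonzero parallel idempotent. It is holomorphic, and it extends to $T_C$ by reflexivity. By primeness it is the identity. Hence $\sigma\in\mathbb C\sigma_0$.

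The module of reflexive 2-forms is finitely generated. So for a rational $\xi'$ close enough to $\xi$, the only forms with the same $\xi'$-weight as $\sigma_0$ are its multiples. A multiple of $\xi'$ gives a conical action for which $(Y_i,\sigma_0)$ is irreducible.

The original action preserves the line $\mathbb C\sigma_0$. Its weight there is $\ell$, because the top powers of $\sigma_0$ and $\omega_i$ differ by a unit, which is constant. By (F6), we can conjugate the new action so that $\sigma_0$ becomes $\omega_i$. Taking suitable multiples of the new actions gives all the $\omega_i$ a common weight.

If $Y$ is K-polystable for the given action, apply (F7) on $Y$ itself. Then $\omega$, $\omega_i$ and any form $\sigma$ of weight $\ell$ from $Y_i$ are parallel. The same eigenbundle argument applies inside the indecomposable summand $p_i^*T_{Y_i}$, and gives $\sigma\in\mathbb C\omega_i$.

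**(4)** Let $Y$ be the minimal nilpotent orbit closure in $\mathfrak{sl}_3$. It is the hypertoric variety
$$Y=\Big\{(z,w)\in\mathbb C^6:\sum z_iw_i=0\Big\}/\!/\,\mathbb C^*,$$
with coordinates $x_{ij}=z_iw_j$ and form $\omega$ induced by $\sum dz_i\wedge dw_i$. Its regular locus is simply connected [Nag, §6]. Its vertex is its only singular point, so it is not a nontrivial product.

Give $z$ the weights $(0,1,1)$ and $w$ the weights $(2,1,1)$. Then $x_{12},x_{13}$ have weight $1$, the coordinates $x_{21},x_{31}$ have weight $3$, and the others have weight $2$. The action is conical, and $\omega$ has weight $2$.

The nonzero closed form $\sigma=dx_{12}\wedge dx_{13}$ also has weight $2$. We have $\sigma^2=0$. We also have $\sigma\wedge\omega=0$, because $\{z_1w_2,z_1w_3\}=0$. Therefore
$$(\omega+\sigma)^2=\omega^2 .$$
So $\omega+\sigma$ is a symplectic form of weight $2$ that is not proportional to $\omega$. Thus $Y$ is its own universal cover, is not a nontrivial product, and is not irreducible for this action. ∎
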